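\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsthm,fullpage}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmB}{Theorem B}
\newtheorem*{ThmC}{Theorem C}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\leq{\leqslant}
\def\geq{\geqslant}
\def\lra{\longrightarrow}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\F{\mathbb{F}}
\def\T{\mathbb{T}}
\def\GG{\mathbb{G}}
\def\LL{\mathbb{L}}
\def\EE{\mathbf{E}}
\def\cA{\mathcal{A}}
\def\cP{\mathcal{P}}
\def\cR{\mathcal{R}}
\def\cX{\mathcal{X}}
\def\CP{\mathbb{C}\mathrm{P}}
\def\tr{\mathrm{tr}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Map}{Map}
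\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}

\begin{document}
\title[Isogenies and $E_\infty$ structures]
{Isogenies of formal groups and $E_\infty$ structures on Landweber exact spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which Landweber exact ring spectra admit $E_\infty$ structures,
when the coefficient ring is a local complete intersection and the height at
each prime $p$ is at most $2p-2$. Such a structure exists if and only if the
isogenies of the formal group lift to the coefficient ring compatibly with
Frobenius. In particular every $H_\infty$ ring spectrum of this kind admits an
$E_\infty$ structure. For a given coefficient ring the height condition is
automatic at all but finitely many primes. Up to height $2p-4$ the $p$-complete
realization is functorial and gives an equivalence of homotopy categories. We
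show that this fails at height $2p$.
\end{abstract}
\maketitle

\section*{Introduction}

Landweber's exact functor theorem turns a formal group satisfying a flatness
condition into a homotopy commutative ring spectrum. It does not say whether
the multiplication can be made coherent. Baker and Richter~\cite{BR} used
Robinson's obstruction theory~\cite{Robinson} to construct $E_\infty$ structures
on $K$-theory, on the completed Johnson--Wilson spectra and on completions of
elliptic cohomology. Their argument needs cooperation algebras which are close
to \'etale, and they observe that its obstruction groups no longer vanish for
uncompleted Johnson--Wilson theories of higher height. The general question,
which Landweber exact theories are $E_\infty$, is the realization problem
discussed by Goerss~\cite{Goerss}.

A necessary condition comes from the work of Ando, Hopkins, Strickland and Rezk
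on power operations~\cite{Ando,AHS,Rezk:cong}. Let $R$ be an even periodic
$E_\infty$ ring, with formal group $G$ over $A=\pi_0R$. Power operations exhibit
the quotient of any fibre of $G$ by a finite subgroup as another fibre of $G$.
They do so associatively, and division by the kernel of Frobenius corresponds to
the Frobenius of $A/p$. We call such a rule an \emph{isogeny structure}
(Definition~\ref{def:isog}). It is a notion of commutative algebra. Our main
result is that it is also sufficient, unless the prime is small compared with
the height.

\begin{ThmA}
Let $A$ be a local complete intersection, essentially of finite type over $\Z$,
and let $G$ be a Landweber exact formal group law over $A$. Assume that at each
prime $p$ the height of $G$ is at most $2p-2$. The following are equivalent.
\begin{enumerate}
\item[(a)] The even periodic ring spectrum of $(A,G)$ admits an $E_\infty$ structure.
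\item[(b)] It admits an $H_\infty$ structure.
\item[(c)] The pair $(A,G)$ admits an isogeny structure at every prime.
\end{enumerate}
Moreover, every choice of isogeny structures, one at each prime, is induced by
an $E_\infty$ structure.
\end{ThmA}

The height never exceeds the Krull dimension of $A$, so the hypothesis is
automatic at all primes with $2p-2\geq\dim A$. For general ring spectra (b) does
not imply (a)~\cite{Noel}.

The realization is canonical once a small amount of symmetry is retained. Let
$\mu\subseteq\Z_p^\times$ be the group of $(p-1)$-st roots of unity. An
\emph{Adams action} on a $p$-complete even periodic $E_\infty$ ring is an action
of $\mu$ by $E_\infty$ maps such that $\lambda$ acts on $\pi_{2k}$ by
$\lambda^k$. We write $\Map^\mu$ for the space of equivariant $E_\infty$ maps,
and $\Hom$ for the set of maps of rings with formal groups which preserve
isogeny structures. Call $(A,G)$ \emph{admissible} if it is Landweber exact, $A$
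is Noetherian and $p$-complete, and the cotangent complex $L_{(A/p)/\F_p}$ has
projective dimension at most one. The last condition holds whenever $A/p$ is an
$F$-finite local complete intersection.

\begin{ThmB}
Let $n\leq2p-2$.
\begin{enumerate}
\item[(a)] Every admissible pair of height at most $n$ with an isogeny structure
is $\pi_0$ of an even periodic $E_\infty$ ring with an Adams action.
\item[(b)] For any two such $E_\infty$ rings, the fibres of
\[
\Map^\mu(R,R')\lra\Hom(\pi_0R,\pi_0R')
\]
are $(2p-4-n)$-connected.
\end{enumerate}
Thus the realization is unique up to equivalence if $n\leq2p-3$. If $n\leq2p-4$,
then $\pi_0$ is an equivalence from the homotopy category of these $E_\infty$
rings to the category of admissible pairs of height at most $n$ with isogeny
structure.
\end{ThmB}

The range in Theorem~B is optimal up to an additive constant.

\begin{ThmC}
For every prime $p$ there are even periodic $E_\infty$ rings $R,R'$ with Adams
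actions, admissible and of height $2p$, and an element of $\Hom(\pi_0R,\pi_0R')$
which is induced by no $E_\infty$ map.
\end{ThmC}

We do not know whether Theorem~A itself fails above height $2p-2$.

The best known sufficient condition for an $E_\infty$ structure is Lurie's
theorem~\cite{Lurie:II,BL}. It has no restriction on the prime, but it requires
$G$ to come from a versal $p$-divisible group of dimension one.
Section~\ref{sec:pdiv} uses Theorem~B to extend it, in our range, to a class of
$p$-divisible groups of arbitrary dimension. Realization from power operations
goes back to Goerss and Hopkins~\cite{GH} at height one, and Lawson and
Naumann~\cite{LN} treated forms of $BP\langle2\rangle$ in this way. The work
closest to ours is that of Balderrama~\cite{Bal:def,Bal:power}. He set up
obstruction theories for $K(n)$-local algebras over a Lubin--Tate spectrum, saw
that Rezk's Koszulity theorem~\cite{Rezk:Koszul} bounds the obstruction groups of
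smooth algebras, and deduced lifting theorems at the lowest heights.

Our proof has three steps. At a single height $t$, Koszulity and an argument of
Wall~\cite{Wall} show that an admissible pair with isogeny structure is a cell
complex of dimension at most $t+1$. Next we construct free $E_\infty$ rings with
Adams actions, which need no Lubin--Tate spectrum as a base. Their mapping spaces
have homotopy only in degrees divisible by $2p-2$, so algebraic cell complexes of
dimension at most $2p-1$ lift to topology. Finally we glue the heights, from the
top down. The use of sparseness is in the tradition of Toda~\cite{Toda},
Bousfield~\cite{Bousfield} and Pstr\k{a}gowski~\cite{Pstragowski}, and the gluing
follows the pattern of the construction of $tmf$~\cite{Behrens}.

\subsection*{Notation and tools}
We fix a prime $p$, except in the proof of Theorem~A, and put $q=2p-2$. A
$(-1)$-connected space is a non-empty one, and every space is $(-2)$-connected.
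\begin{itemize}
\item
Formal groups are commutative and one-dimensional, and admit a coordinate. A
\emph{pair} is a ring $A$ with a formal group $G$, and is often denoted by $A$
alone. A map of pairs is a ring homomorphism $f$ together with an isomorphism
$G'\cong f^*G$. Put $v_0=p$, let $v_i$ be the coefficient of $z^{p^i}$ in the
$p$-series, and let $I_t=(v_0,\dots,v_{t-1})$. The height is at most $n$ if
$I_{n+1}=A$. A Noetherian Landweber exact pair has finite height.
\item
For $t\geq1$, a pair is \emph{$t$-complete} if $v_0,\dots,v_{t-1}$ is a regular
sequence, $A$ is $I_t$-adically complete and $v_t$ is a unit. For any pair we put
\[
\widehat A_t=\lim_mA/I_t^m,\qquad \Lambda_tA=\lim_m\,(A/I_t^m)[v_t^{-1}].
\]
If $A$ is Noetherian and Landweber exact, these are flat Noetherian $A$-algebras
and $\Lambda_tA$ is $t$-complete.
\item
A ring spectrum $R$ is \emph{periodic} if its odd homotopy vanishes and $\pi_2R$
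contains a unit. Then $\pi_0R$ is a pair, with formal group $\Spf R^0\CP^\infty$.
A Landweber exact pair $A$ comes from a periodic homotopy commutative ring
spectrum $\underline A$, unique up to equivalence. We write $L_t$ for
$K(t)$-localization. If $\pi_0R$ is Noetherian and Landweber exact, then $L_tR$ is
periodic and $\pi_0L_tR=\Lambda_t\pi_0R$. See~\cite{HS} for these facts.
\end{itemize}

\section{Isogeny structures}\label{sec:isog}

A \emph{test point} of a pair $(A,G)$ consists of a ring $C$ in which $p$ is
nilpotent, a homomorphism $x\colon A\to C$, and a closed subgroup
$H\subseteq x^*G$ which is finite and locally free over $C$.

\begin{defn}\label{def:isog}
An \emph{isogeny structure} at $p$ assigns to each test point a homomorphism
$x_H\colon A\to C$ and an isogeny $\varphi_H\colon x^*G\to x_H^*G$ with kernel
$H$, subject to the following conditions.
\begin{enumerate}
\item[(a)] The assignment commutes with base change in $C$.
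\item[(b)] We have $x_0=x$ and $\varphi_0=\mathrm{id}$. If $H\subseteq K$, then
$x_K=(x_H)_{K/H}$ and $\varphi_K=\varphi_{K/H}\circ\varphi_H$.
\item[(c)] If $pC=0$ and $H$ is the kernel of the relative Frobenius, then
$x_H(a)=x(a)^p$ and $\varphi_H$ is the relative Frobenius.
\end{enumerate}
An \emph{isogeny pair} is a pair with an isogeny structure. A \emph{morphism} is a
map of pairs compatible with these assignments.
\end{defn}

This is the form taken, away from a single height, by the descent data
of~\cite{AHS} together with the Frobenius congruence of~\cite{Rezk:cong}. For
$\lambda\in\Z_p^\times$, the automorphism $(\mathrm{id},[\lambda])$ of a
$p$-complete isogeny pair is a morphism, because $[\lambda]$ preserves finite
subgroups and commutes with isogenies.

A subgroup of order $p^r$ is cut out by a monic polynomial whose lower
coefficients $c=(c_1,\dots,c_{p^r})$ are nilpotent. So the test points of order
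$p^r$ are the continuous homomorphisms out of a quotient $S_r(A)$ of the
$(p,c)$-adic completion of $A[c]$. The ring $S_r(A)$ is functorial in the pair. An
isogeny structure therefore amounts to homomorphisms and power series
\[
\psi_r\colon A\lra S_r(A),\qquad\varphi_r\in S_r(A)[[z]]
\]
satisfying certain identities, and morphisms are the maps of pairs which preserve
them. If $A$ is $t$-complete, then $S_r(A)$ is a finite projective $A$-module. This
follows from Strickland's theorem~\cite{Str:sub} on the Lubin--Tate ring, by the
descent recalled in Section~\ref{sec:power}.

Isogenies preserve height. Hence $\psi_r$ is continuous for the $I_t$-adic
topologies, and $x_H$ factors through $(A/I_t^m)[v_t^{-1}]$ for some $m$ whenever
$x$ does. So an isogeny structure on a Noetherian Landweber exact pair $A$ induces
one on $\Lambda_tA$. Every morphism from $A$ to a $t$-complete isogeny pair factors
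uniquely through $\Lambda_tA$.

\begin{lem}\label{lem:fracture}
Let $A$ be a Noetherian Landweber exact pair and let $t\geq1$.
\begin{enumerate}
\item[(a)] There is an exact sequence
$0\to\widehat A_t\to\widehat A_{t+1}\times\Lambda_tA\to\Lambda_t\widehat A_{t+1}\to0$.
\item[(b)] If $A$ is $I_t$-adically complete, then $S_r(A)$ is the equalizer of
\[
\prod_{t\leq s}S_r(\Lambda_sA)\rightrightarrows\prod_{t\leq s<s'}S_r(\Lambda_s\Lambda_{s'}A).
\]
In particular, if $A$ has an isogeny structure, a map from an isogeny pair to $A$
is a morphism as soon as its composites with $A\to\Lambda_sA$ are morphisms for
all $s\geq t$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $C$ be any Noetherian $A$-algebra. The arithmetic square of $C/I_t^m$ with
respect to $v_t$ is a short exact sequence. Its limit over $m$ is (a), with $C$ in
place of $A$.

We claim that $\widehat C_t$ is the equalizer of
$\prod_{t\leq s}\Lambda_sC\rightrightarrows\prod_{t\leq s<s'}\Lambda_s\Lambda_{s'}C$.
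This is trivial for large $t$, and we use descending induction. By the claim for
$t+1$, applied to $C/I_t^m$, the ring $\widehat C_{t+1}/I_t^m$ injects into
$\prod_{s>t}\Lambda_sC/I_t^m$. Inverting $v_t$ and taking the limit shows that
$\Lambda_t\widehat C_{t+1}$ injects into $\prod_{s>t}\Lambda_t\Lambda_sC$. The claim
for $t$ now follows from (a).

For (b), apply the claim to the finite $A$-algebras $S_r(A)/(p,c)^m$, whose
formation commutes with base change, and pass to the limit.
\end{proof}

\section{Power operations}\label{sec:power}

Fix $t\geq1$ and write $I=I_t$. Let $E$ be the Lubin--Tate spectrum of the Honda
formal group of height $t$ over $\F_{p^t}$. The extended Morava stabilizer group
$\GG$ acts on it by $E_\infty$ maps~\cite{GH}. Put $E^\vee_*X=\pi_*L_t(E\wedge X)$.

For a $t$-complete pair $A$, let $\EE A$ be the $I$-adic completion of the
$A\otimes E_0$-algebra classifying isomorphisms between the two formal groups.
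Modulo each power of $I$ it is an ind-\'etale Galois extension of $A$ with group
$\GG$. By Galois descent, maps of $t$-complete pairs $A\to A'$ correspond to
$\GG$-equivariant $E_0$-algebra maps $\EE A\to\EE A'$. If $R$ is periodic and
$\pi_0R$ is $t$-complete, then $E_0^\vee R=\EE\pi_0R$.

We will use the following known results. Here $\tr$ is the ideal generated by
transfers from the subgroups $\Sigma_i\times\Sigma_{p^r-i}$ with $0<i<p^r$.

\begin{thm}[\cite{Ando,AHS,Str:sym,Rezk:cong}]\label{thm:known}{\ }
\begin{enumerate}
\item[(a)] We have $E^0B\Sigma_{p^r}/\tr\cong S_r(E_0)$, the universal subgroup
being the divisor of the permutation representation. The total power operations on
$E^0$ and $E^0\CP^\infty$ define an isogeny structure on $E_0$.
\item[(b)] There is a monad $\T$ on $E_0$-modules, taking free modules to
polynomial algebras, which acts on $\pi_0$ of every $K(t)$-local $H_\infty$
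$E$-algebra. If $M$ is a free $E$-module on even generators, the free $K(t)$-local
$E_\infty$ $E$-algebra on $M$ is periodic, and its $\pi_0$ is the completion of
$\T\pi_0M$.
\item[(c)] On $t$-complete $E_0$-algebras $B$, $\T$-algebra structures correspond
to isogeny structures for which $E_0\to B$ is a morphism, and $\T$-algebra maps
correspond to $E_0$-linear morphisms. For $\pi_0$ of an $H_\infty$ $E$-algebra,
$\psi_r$ is the total power operation modulo $\tr$.
\end{enumerate}
\end{thm}

Part (c) is Rezk's congruence criterion, which applies because $B$ has no
$p$-torsion.

Let $A$ be a $t$-complete isogeny pair. A point of $\EE A$ is a point of $A$ and a
point of $E_0$ with isomorphic formal groups, and we can divide both by the same
subgroup. So $\EE A$ is a $\T$-algebra, on which $\GG$ acts by morphisms. Since
$S_r(A')\to S_r(\EE A')$ is injective, a map $A\to A'$ between $t$-complete isogeny
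pairs is a morphism if and only if $\EE A\to\EE A'$ is a map of $\T$-algebras.

\begin{prop}\label{prop:necessary}
Let $R$ be a periodic $H_\infty$ ring spectrum such that $\pi_0R$ is either
$t$-complete, or Noetherian and Landweber exact. Then power operations define an
isogeny structure on $\pi_0R$, natural for $H_\infty$ maps.
\end{prop}
\begin{proof}
Suppose first that $A=\pi_0R$ is $t$-complete, so that $R$ is $K(t)$-local. As
$B\Sigma_{p^r}$ is $K(t)$-locally dualizable~\cite{HS}, Theorem~\ref{thm:known}(a)
and descent along $A\to\EE A$ give $R^0B\Sigma_{p^r}/\tr\cong S_r(A)$. The total
power operations on $R^0$ and on a coordinate in $R^0\CP^\infty$ give $\psi_r$ and
$\varphi_r$. The required identities may be checked after applying the $H_\infty$
map $R\to L_t(E\wedge R)$, where they hold by Theorem~\ref{thm:known}.

The ring $S_r(A)$ is generated over $A$ by the Chern classes of the permutation
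representation. So the isomorphism $R^0B\Sigma_{p^r}/\tr\cong S_r(A)$ is natural
even for maps to an $s$-complete ring with $s<t$, and the same is then true of
$\psi_r$ and $\varphi_r$.

Now let $A$ be Noetherian and Landweber exact. Apply the first case to the
$H_\infty$ rings $L_sR$ and $L_sL_{s'}R$. The resulting maps $A\to S_r(\Lambda_sA)$
agree in $S_r(\Lambda_s\Lambda_{s'}A)$, and so do the resulting power series. Since
$S_r(A)=S_r(\widehat A_1)$, Lemma~\ref{lem:fracture}(b) glues them to $\psi_r$ and
$\varphi_r$. The identities and naturality hold because they hold over each
$\Lambda_sA$.
\end{proof}

This proves that (b) implies (c) in Theorem~A.

\section{Free $E_\infty$ rings with Adams actions}\label{sec:free}

We keep $t$ fixed. Let $\cR_t$ be the $\infty$-category of periodic $E_\infty$ rings
with $t$-complete $\pi_0$ and an Adams action. The order of $\mu$ is prime to $p$,
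so for $R\in\cR_t$ we have
\begin{equation}\label{eqn:sparse}
\pi_iR^{h\mu}=\begin{cases}\pi_iR&\text{if $q$ divides $i$},\\0&\text{otherwise}.\end{cases}
\end{equation}

An object of $\cR_t$ need not be an $E$-algebra, and the $K(t)$-local sphere is not
even. We therefore construct another base. For a set $Y$, let $X_Y$ be the
$p$-completion of $BP\vee S^2\vee\bigvee_YS^0$. Let $\mu$ act on $S^2$ through
$\mu\subseteq\Z_p^\times$, and trivially on the other summands. Form the free
$E_\infty$ ring on $X_Y$, identify the unit of $BP$ with $1$, invert the class
$\beta$ of $S^2$, and localize at $K(t)$. Call the result $F_Y$. We put
$D=F_\varnothing$ and $D_0=\pi_0D$, and write $F_1$ when $Y$ has one element.

\begin{prop}\label{prop:free}{\ }
\begin{enumerate}
\item[(a)] The ring $F_Y$ belongs to $\cR_t$. The algebra $\EE D_0$ is a completed
localization of a polynomial $E_0$-algebra, and $\EE\pi_0F_Y$ is the completion of
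the free $\T$-algebra over $\EE D_0$ on $Y$.
\item[(b)] For a $t$-complete isogeny pair $A$, morphisms $\pi_0F_Y\to A$ correspond
to triples consisting of a class in $\underline A^0BP$ restricting to $1$ on the
bottom cell, a unit in $\pi_2\underline A$, and a function $Y\to A$. In particular
there is a morphism $D_0\to A$.
\item[(c)] For $R\in\cR_t$, the fibres of $\Map^\mu(F_Y,R)\to\Hom(\pi_0F_Y,\pi_0R)$
are $(q-1)$-connected.
\end{enumerate}
\end{prop}
\begin{proof}
(a) The $E$-module $E\wedge BP$ is free on even generators, one of which is the
unit. By Theorem~\ref{thm:known}(b), $E^\vee_*F_Y$ is even, and $B=E^\vee_0F_Y$ is
obtained from a free $\T$-algebra by inverting an element and completing.

The unital map $BP\to F_Y$ makes $F_Y$ complex orientable. Let $F_Y/I$ be its Koszul
quotient by $v_0,\dots,v_{t-1}$. By the description of $B$, the group $E_*(F_Y/I)$ is
even. By Landweber exactness of $E$, it is obtained from $\pi_*(F_Y/I)$ by a flat base
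change which is faithfully flat modulo $I$. So $F_Y/I$ is even. As $F_Y$ is
$I$-complete, Nakayama's lemma, applied to one $v_i$ at a time, shows that $F_Y$ is
even and that the sequence is regular. Hence $\pi_0F_Y$ is $t$-complete, with
$\EE\pi_0F_Y=B$.

It remains to see that the action is an Adams action. Let $\lambda\in\mu$ act
diagonally on $L_t(E\wedge F_Y)$, where the action on $E$ is through the centre of
$\GG$ and is $\lambda^k$ on $\pi_{2k}E$. This action fixes $E_0BP$, because that group
is torsion free and $H_*(BP;\Q)$ lies in degrees divisible by $q$. It also fixes
$E_0S^2=E_{-2}\beta$ and the elements of $Y$. The induced automorphism of $B$ is a
morphism, and after composition with a suitable $(\mathrm{id},[\lambda^{\pm1}])$ it is
a morphism under $E_0$. So its underlying ring map is a map of $\T$-algebras. It fixes
the generators, and is therefore the identity. Thus $\mu$ acts trivially on
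$\pi_0F_Y\subseteq B$, and it acts on $\beta$ by $\lambda$.

(b) Morphisms $\pi_0F_Y\to A$ are $\GG$-equivariant $\T$-algebra maps $B\to\EE A$. By
freeness, these are the equivariant $E_*$-linear maps
$E_*^\vee X_Y\to E_*\otimes_{E_0}\EE A$ which preserve the unit and send $\beta$ to a
unit. By Galois descent, they correspond to the $\pi_*\underline A$-linear maps
$\underline A_*(BP\vee S^2\vee\bigvee_YS^0)\to\pi_*\underline A$ with the same
properties. These are the triples described.

(c) The space $\Map^\mu(F_Y,R)$ is a product of three spaces: the unital maps
$BP\to R^{h\mu}$, the equivariant maps $S^2\to R$ representing units, and
$(\Omega^\infty R^{h\mu})^Y$. The cells of $BP$ have dimensions divisible by $q$. So, as
in \eqref{eqn:sparse}, all three spaces have homotopy only in degrees divisible by $q$.
Their components are the triples of (b).
\end{proof}

\section{Cell structures on isogeny pairs}\label{sec:cells}

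Let $\cP$ be the $\infty$-category of equivariant $D$-algebras of the form $F_Y$. It has
all small coproducts, and its objects are cogroups, since
$\Map^\mu_D(F_1,R)=\Omega^\infty R^{h\mu}$. By Proposition~\ref{prop:free}, its homotopy
category $h\cP$ is the category of the isogeny pairs $\pi_0F_Y$ under $D_0$.

Let $\cX$ and $\cA$ be the $\infty$-categories of \emph{models} of $\cP$ and $h\cP$, that
is, of presheaves of spaces which take coproducts to products. We use the following
general facts~\cite[\S2]{Bal:def}. These categories are cocomplete. Every model is the
geometric realization of a simplicial object of representable models. The functor $u$ of
evaluation at $F_1$ is conservative and preserves geometric realizations. Finally, a
coproduct-preserving functor from $\cP$ or $h\cP$ to a cocomplete $\infty$-category
extends uniquely to a colimit-preserving functor on models.

To \emph{attach a $j$-cell} to a model $X$ along a map $S^{j-1}\to uX$ is to form the
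pushout of $X$ along $S^{j-1}\otimes F_1\to F_1$. A \emph{complex of dimension at most
$m$} is obtained from the initial model by attaching sets of $j$-cells for $j=0,\dots,m$
in turn.

By Proposition~\ref{prop:free}(b), a $t$-complete isogeny pair $A$ under $D_0$ defines a
discrete model $F_Y\mapsto A^Y$ in $\cA$. Maps between two such models are the morphisms
under $D_0$, as one sees by precomposing with a surjection $\pi_0F_Y\to A$. The aim of
this section is the following result, which holds for all $p$ and $t$.

\begin{thm}\label{thm:cells}
Let $A$ be a $t$-complete isogeny pair under $D_0$ such that $L_{(A/I)/\F_p}$ has
projective dimension at most one. Then $A$ is a complex of dimension at most $t+1$ in
$\cA$.
\end{thm}

The functor $F_Y\mapsto\pi_0F_Y$ takes coproducts to completed tensor products. It
therefore extends to a colimit-preserving functor from $\cA$ to derived $I$-complete
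animated $D_0$-algebras. Geometric realizations of connective complete modules are
complete, so the underlying space of this algebra is given by $u$. We use the same
letter for a model and its algebra.

The cotangent complex of a model carries power operations, which we now recall.

\begin{thm}[\cite{Rezk:Koszul}, {\cite[\S\S4, 6]{Bal:power}}]\label{thm:Koszul}
Let $\Delta=\bigoplus_{r\geq0}\Delta[r]$ be the graded ring of operations on the
indecomposables of augmented $\T$-algebras. Then $\Delta[0]=E_0$, and each $\Delta[r]$ is
a finite free left $E_0$-module.
\begin{enumerate}
\item[(a)] For a $\T$-algebra $B$, the module $\Delta_B=B\otimes_{E_0}\Delta$ is naturally
a graded ring. For maps of $\T$-algebras $B''\to B'\to B$, the module
$B\otimes_{B'}\Omega_{B'/B''}$ is naturally a $\Delta_B$-module. If $B'$ is free over $B''$
on a set $Y$, this module is free on the elements $dy$.
\item[(b)] The ring $\Delta$ is Koszul of length $t$. That is, the weight $r$ part of its
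reduced bar complex has homology only in degree $r$, and this homology is a finite free
left $E_0$-module which vanishes for $r>t$.
\end{enumerate}
\end{thm}

Take $B=\EE A$ and let $\Delta_A[r]=\Delta_B[r]^{\GG}$. By Galois descent this is a finite
projective left $A$-module, $\Delta_A=\bigoplus_r\Delta_A[r]$ is a graded ring with
$\Delta_A[0]=A$, and $\Delta_B=B\otimes_A\Delta_A$. The reduced bar complexes of $\Delta$
and $\Delta_A$ both become that of $\Delta_B$ after base change. Hence $\Delta_A$ is Koszul
of length $t$. We obtain the Koszul resolution of bimodules (see~\cite[\S4]{Rezk:Koszul})
\begin{equation}\label{eqn:Koszul}
0\to\Delta_A\otimes_AC_t\otimes_A\Delta_A\to\cdots\to
\Delta_A\otimes_AC_0\otimes_A\Delta_A\to\Delta_A\to0,
\end{equation}
where each $C_s$ is an $A$-bimodule which is finite projective on the left.

The right action of $A$ on $\Delta_A[r]$ is through $\psi_r$, which is continuous. So $I$
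acts nilpotently on the right of $\Delta_A[r]/I\Delta_A[r]$ and of $C_s/IC_s$. In
particular $\Delta_A\otimes^L_A-$ preserves maps which are equivalences modulo $I$, and
derived $I$-completion lifts to complexes of $\Delta_A$-modules. From now on
\emph{complete} means derived $I$-complete, and a \emph{free} module means the completion
of a free module.

For a morphism $\pi_0F_Y\to A$, Theorem~\ref{thm:Koszul}(a) and descent make the completion
of $A\otimes\Omega_{\pi_0F_Y/D_0}$ into a free $\Delta_A$-module on $Y$, functorially.
Extending by colimits, we get a functor $\LL$ from $\cA_{/A}$ to connective complete
complexes of $\Delta_A$-modules. By Proposition~\ref{prop:free}(a), the underlying
$A$-module of $\LL A'$ is the completion of $A\otimes^L_{A'}L_{A'/D_0}$. Attaching $j$-cells
to $A'$ attaches a free module in degree $j$ to $\LL A'$, with one generator for each cell.

\begin{lem}\label{lem:Ext}
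Let $A$ be as in Theorem~\ref{thm:cells} and let $N$ be a complete $\Delta_A$-module. Then
$\Ext^j_{\Delta_A}(\LL A,N)=0$ for $j>t+1$.
\end{lem}
\begin{proof}
The ring $\EE D_0/I$ is a localization of a polynomial algebra over $\F_{p^t}$, and it is
faithfully flat and ind-\'etale over $D_0/I$. Projectivity descends along faithfully flat
maps, so $L_{(D_0/I)/\F_p}$ is a projective module. By transitivity,
$\LL A\otimes^L_AA/I=L_{(A/I)/(D_0/I)}$ has projective dimension at most one. Choose a free
$A$-module mapping onto $\pi_0\LL A$. The fibre of this map is complete and is projective
modulo $I$, so it is a retract of a free module. Hence $\Ext^j_A(\LL A,N')=0$ for $j>1$ and
every complete $A$-module $N'$.

By \eqref{eqn:Koszul}, $\RHom_{\Delta_A}(\LL A,N)$ has a finite filtration with quotients
\[
\RHom_A\bigl(\LL A,\Hom_A(C_s,N)\bigr)[-s],\qquad0\leq s\leq t.
\]
The $A$-module structure on $\Hom_A(C_s,N)$ comes from the right action on $C_s$. It is
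complete, because $N$ is complete and $I$ acts nilpotently on the right of $C_s/IC_s$. The
lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cells}]
Put $m=t+1\geq2$. Attaching $j$-cells to a model leaves $\pi_i$ unchanged for $i<j-1$ and is
surjective on $\pi_{j-1}$, as one sees on the underlying algebras. So, by the usual
procedure, there is a complex $A'$ of dimension at most $m-1$ with a map $A'\to A$ which is
bijective on $\pi_0$, such that $\pi_iA'=0$ for $0<i<m-1$.

Let $M$ be the cofibre of $\LL A'\to\LL A$. Its underlying $A$-module is the completion of
$L_{A/A'}$. By the Hurewicz theorem for the cotangent complex~\cite[\S25.3.6]{Lurie:SAG}, $M$
is $m$-connective and
\begin{equation}\label{eqn:Hurewicz}
\pi_{m-1}A'\cong\pi_mM.
\end{equation}
The complex $\LL A'$ is built from free modules in degrees at most $m-1$. So
Lemma~\ref{lem:Ext} gives $\Ext^j_{\Delta_A}(M,N)=0$ for $j>m$ and all complete $N$.

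Put $P=\pi_mM$. Then $\Ext^1(P,N)$ injects into $\Ext^{m+1}(M,N)=0$, so $P$ is a retract of a
free module. If $\pi_jM$ were the next non-zero homotopy group, then
$\Hom(\pi_jM,N)=\Ext^j(M,N)$ would vanish for $N=\pi_jM$, which is absurd. Thus $M\simeq P[m]$.

By the Eilenberg swindle there is a free module $P'$ such that $P\oplus P'$ is free. Attach to
$A'$ one $(m-1)$-cell along the constant map at $0$ for each generator of $P'$. This preserves
the properties of $A'$ and replaces $M$ by $M\oplus P'[m]$. So we may assume that $P$ is free.

Use \eqref{eqn:Hurewicz} to represent a basis of $P$ by maps $S^{m-1}\to uA'$, and attach
$m$-cells along them. We obtain a complex $A''$ of dimension at most $m$, which maps to $A$
because $A$ is discrete. By naturality of the Hurewicz map, the cofibre of $\LL A'\to\LL A''$
maps to $M$ by an equivalence. So $A''\to A$ is bijective on $\pi_0$ and has vanishing
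completed cotangent complex. By the Hurewicz theorem again, it is an equivalence.
\end{proof}

\section{Realization at a single height}\label{sec:local}

\begin{thm}\label{thm:local}
Let $t\leq2p-2$, and let $A$ be a $t$-complete isogeny pair such that $L_{(A/I)/\F_p}$ has
projective dimension at most one. There are $R\in\cR_t$ and an isomorphism of isogeny pairs
$A\cong\pi_0R$ such that, for every $R'\in\cR_t$, the fibres of
\[
\Map^\mu(R,R')\lra\Hom(A,\pi_0R')
\]
are $(2p-4-t)$-connected. If $t\leq2p-3$, then every realization of $A$ in $\cR_t$ is
equivalent to $R$, and so has the same property.
\end{thm}
\begin{proof}
The functor $\cP\to h\cP$ extends to a colimit-preserving functor $\cX\to\cA$, which we write
as $X\mapsto X^{\mathrm{alg}}$. The inclusion of $\cP$ extends to a colimit-preserving functor
$X\mapsto|X|$ from $\cX$ to $K(t)$-local equivariant $E_\infty$ $D$-algebras. The right adjoint
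$\nu$ of the latter satisfies $u\nu R'=\Omega^\infty R'^{h\mu}$.

The natural map
\begin{equation}\label{eqn:compare}
uX\lra uX^{\mathrm{alg}}
\end{equation}
has $(q-1)$-connected fibres. For $X=F_Y$ this is \eqref{eqn:sparse}. It follows in general
because both sides commute with geometric realizations, and colimits preserve the connectivity
of maps.

Choose a morphism $D_0\to A$ by Proposition~\ref{prop:free}(b). By Theorem~\ref{thm:cells}, $A$
is a complex of dimension at most $t+1\leq q+1$. Its attaching maps are defined on spheres of
dimension at most $q$, so they lift along \eqref{eqn:compare}. Lifting them one dimension at a
time gives a complex $X\in\cX$ of dimension at most $t+1$ with $X^{\mathrm{alg}}\simeq A$. Put
$R=|X|$.

To compute $\pi_*R$, write $X$ as the realization of a simplicial object $P_\bullet$ of $\cP$.
Then $\pi_0P_\bullet$ is a simplicial resolution of $A$. The sequence $v_0,\dots,v_{t-1}$ is
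regular on $A$ and on each $\pi_0P_k$, so $\pi_0P_\bullet/I$ is a resolution of $A/I$. The Koszul
quotient $R/I$ is the geometric realization of the spectra $P_\bullet/I$, and the associated
spectral sequence collapses to give
\[
\pi_*(R/I)=(A/I)[\beta^{\pm1}].
\]
As in Proposition~\ref{prop:free}, $R$ is therefore periodic and $\pi_0R$ is $t$-complete. The
morphism $\pi_0P_0\to\pi_0R$ factors through the surjective morphism $\pi_0P_0\to A$. The
resulting map $A\to\pi_0R$ is then a morphism. It is bijective modulo $I$, and hence bijective.
It follows that $\mu$ acts trivially on $\pi_0R$, and so $R\in\cR_t$.

Now let $R'\in\cR_t$, and fix an equivariant map $D\to R'$. The map $\nu R'\to\pi_0R'$ to the
discrete model has $(q-1)$-connected fibres after applying $u$. Since $X$ is a complex of
dimension at most $t+1$, induction over its skeleta shows that the fibres of
\[
\Map^\mu_D(R,R')=\Map_{\cX}(X,\nu R')\lra\Map_{\cX}(X,\pi_0R')=\Hom_{D_0}(A,\pi_0R')
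\]
are $(q-2-t)$-connected. By Proposition~\ref{prop:free}(c), the maps $D\to R'$ inducing a given
morphism form a $(q-1)$-connected space. So the fibres of $\Map^\mu(R,R')\to\Hom(A,\pi_0R')$ are
also $(q-2-t)$-connected, and $q-2-t=2p-4-t$.

If $t\leq2p-3$ these fibres are non-empty. An isomorphism $A\cong\pi_0R'$ is then induced by a map
$R\to R'$, which is an equivalence.
\end{proof}

\section{$E_\infty$ structures on Landweber exact spectra}\label{sec:global}

Let $A$ be admissible. The ring $\Lambda_tA/I_t$ is a localization of the quotient of $A/p$ by a
regular sequence, so its cotangent complex over $\F_p$ has projective dimension at most one. Thus
Theorem~\ref{thm:local} applies to $\Lambda_tA$ for $t\leq2p-2$.

\begin{proof}[Proof of Theorem~B]
(a) By descending induction on $t$, we construct a periodic $E_\infty$ ring $R^{(t)}$ with an Adams
action and an isomorphism of pairs $\widehat A_t\cong\pi_0R^{(t)}$, such that $A\to\pi_0R^{(t)}$ is
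a morphism. For $t=n$ we have $\widehat A_n=\Lambda_nA$, and Theorem~\ref{thm:local} provides
$R^{(n)}$.

Let $1\leq t<n$, and let $R_t\in\cR_t$ be the realization of $\Lambda_tA$ given by
Theorem~\ref{thm:local}. The ring $L_tR^{(t+1)}$ belongs to $\cR_t$. By
Proposition~\ref{prop:necessary}, the composite
\[
A\lra\pi_0R^{(t+1)}\lra\pi_0L_tR^{(t+1)}=\Lambda_t\widehat A_{t+1}
\]
is a morphism, so it factors through a morphism from $\Lambda_tA$. Since $t\leq n-1\leq2p-3$, this
morphism is induced by an equivariant $E_\infty$ map $R_t\to L_tR^{(t+1)}$. Define
\begin{equation}\label{eqn:pullback}
R^{(t)}=R^{(t+1)}\times_{L_tR^{(t+1)}}R_t.
\end{equation}
A coordinate on $G$ gives compatible units in $\pi_2$, and compatible complex orientations, for the
three rings on the right. Lemma~\ref{lem:fracture}(a) and the Mayer--Vietoris sequence show that
$R^{(t)}$ is periodic, that $\pi_0R^{(t)}=\widehat A_t$, and that its formal group is $G$. The action
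of $\mu$ is an Adams action. The projections induce equivalences $L_tR^{(t)}\simeq R_t$ and
$L_sR^{(t)}\simeq L_sR^{(t+1)}$ for $s>t$. Hence $A\to\pi_0R^{(t)}$ is a morphism, by
Lemma~\ref{lem:fracture}(b). As $\widehat A_1=A$, the ring $R^{(1)}$ is the required realization.

(b) There is nothing to prove if $n=2p-2$, so let $n\leq2p-3$. Fix a morphism
$f\colon\pi_0R\to\pi_0R'$. Let $R'^{(t)}$ be the $I_t$-adic completion of $R'$. By
Lemma~\ref{lem:fracture}(a), it is a pullback as in \eqref{eqn:pullback}, with $L_tR'$ in place of
$R_t$. Let $\Phi_t$, $\Psi_t$ and $\Psi_t'$ be the spaces of equivariant maps inducing $f$ from $R$ to
$R'^{(t)}$, $L_tR'$ and $L_tR'^{(t+1)}$ respectively. Then
\[
\Phi_n=\Psi_n,\qquad\Phi_t=\Phi_{t+1}\times_{\Psi_t'}\Psi_t\quad(t<n).
\]
Maps from $R$ to a $K(t)$-local ring are the same as maps from $L_tR$. So $\Psi_t$ and $\Psi'_t$ are
$(2p-4-t)$-connected, by Theorem~\ref{thm:local}. For $t<n$ they are thus $(2p-3-n)$-connected. By
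descending induction every $\Phi_t$ is $(2p-4-n)$-connected, and $\Phi_1$ is the fibre over $f$.
\end{proof}

\begin{proof}[Proof of Theorem~A]
An $E_\infty$ ring is $H_\infty$, and (b) implies (c) by Proposition~\ref{prop:necessary}. Suppose
that an isogeny structure is given at each prime. Landweber exactness makes $A$ flat over $\Z$, and
$L_{A/\Z}$ has projective dimension at most one. So each $p$-completion $A^\wedge_p$ is admissible, and
Theorem~B realizes it by an $E_\infty$ ring $R_p$. Put $\widehat R=\prod_pR_p$. The coordinate of $G$
gives a unit $\beta\in\pi_2\widehat R$.

The obstructions to lifting $A\otimes\Q\to\pi_0\widehat R\otimes\Q$ to an $E_\infty$ map
$A\otimes\Q\to\widehat R\otimes\Q$ lie in the groups
\[
\Ext^{j+1}_{A\otimes\Q}\bigl(L_{(A\otimes\Q)/\Q},\,\pi_j\widehat R\otimes\Q\bigr),\qquad j\geq1,
\]
which vanish. Since $\Q[\beta]$ is a free rational $E_\infty$ ring, a lift extends over
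$(A\otimes\Q)[\beta^{\pm1}]$. Define
\[
R=\widehat R\times_{\widehat R\otimes\Q}(A\otimes\Q)[\beta^{\pm1}].
\]
The arithmetic square for $A$ gives $\pi_*R=A[\beta^{\pm1}]$. Over a $\Q$-algebra, isomorphisms of formal
groups correspond bijectively to isomorphisms of their Lie algebras. So the formal group of
$(A\otimes\Q)[\beta^{\pm1}]$ is identified with $G$, compatibly with the identification over
$\pi_0\widehat R$. Hence $R$ has formal group $G$, and its underlying ring spectrum is $\underline A$.
Its $p$-completion is $R_p$, so it induces the given isogeny structures.
\end{proof}

Definition~\ref{def:isog} also makes sense for a formal group over a $p$-adic formal scheme $Z$, with
test points $x\colon\Spec C\to Z$. Here a coordinate need only exist locally.

\begin{cor}\label{cor:sheaf}
Let $Z$ be a separated $p$-adic formal scheme with a formal group $G$ of height at most $n$ and an
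isogeny structure. Suppose that $Z$ is covered by $m+1$ affine opens which are admissible pairs, and that
$n+m\leq2p-2$. Then $Z$ carries a sheaf of $E_\infty$ rings, locally periodic, with $\pi_0=\mathcal O_Z$
and formal group $G$, which induces the given isogeny structure.
\end{cor}
\begin{proof}
Modulo a nilpotent ideal, any $H$ is the kernel of a power of Frobenius. So $x$ and $x_H$ agree on
underlying spaces, and the isogeny structure restricts to open subsets. The intersections of the members
of the cover give a diagram of admissible isogeny pairs, indexed by a poset whose nerve has dimension
$m$. By Theorem~B we can lift its vertices and, if $m\geq1$, its edges. The obstruction to lifting a
$k$-simplex with $k\geq2$ lies in $\pi_{k-2}$ of a fibre in Theorem~B(b). This group vanishes, as
$k-2\leq2p-4-n$. So the diagram lifts to $E_\infty$ rings. Each of these rings defines a sheaf on its
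affine open, by localization and $p$-completion. The lifted diagram is a gluing datum for these sheaves.
\end{proof}

\section{$p$-divisible groups of higher dimension}\label{sec:pdiv}

Let $A$ be the completion of a smooth $W(k)$-algebra along an ideal containing $p$, where $k$ is a perfect
field. Call a $p$-divisible group $\mathcal G$ over $A$ \emph{versal} if its classifying map, from $\Spf A$
to the moduli stack of $p$-divisible groups, is formally \'etale.

\begin{thm}\label{thm:pdiv}
Let $\mathcal G$ be versal, and let $\mathcal M\subseteq\mathcal G$ be a $p$-divisible subgroup of
multiplicative type such that $\mathcal G/\mathcal M$ has dimension one. Suppose that the formal group $G$
of $\mathcal G/\mathcal M$ has a coordinate and has height at most $2p-2$. Then $(A,G)$ is Landweber exact,
and $\underline A$ admits an $E_\infty$ structure.
\end{thm}
\begin{proof}
At a closed point, $\mathcal G$ is the product of its multiplicative, local-local and \'etale parts, and the
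completed local ring is its universal deformation ring. Deforming the factors separately gives a section of
the map from this deformation space to the Lubin--Tate space of $G$. That map is therefore formally smooth.
So $(A,G)$ is Landweber exact, and hence admissible.

We construct an isogeny structure. The rings $S_r(A)/(p,c)^m$ are finite over $A$, so it suffices to consider
test points $(x,H)$ with $x$ continuous. Let $H$ have order $p^r$, and let $K_H$ be its preimage under
$x^*\mathcal G[p^r]\to x^*(\mathcal G/\mathcal M)[p^r]$. This is an extension of $H$ by $x^*\mathcal M[p^r]$.
Modulo a nilpotent ideal containing $p$, the group $H$ is the kernel of the $r$-th power of Frobenius. There
$K_H$ contains the corresponding kernel on $x^*\mathcal G$ and has the same order, so the two agree. Thus
$x^*\mathcal G/K_H$ is a deformation of the $r$-th Frobenius twist of $x^*\mathcal G$.

By versality there is a unique point $x_H$, lifting the Frobenius twist of $x$, with a compatible isomorphism
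$x_H^*\mathcal G\cong x^*\mathcal G/K_H$. By rigidity of groups of multiplicative type, this isomorphism matches
$x_H^*\mathcal M$ with the image of $x^*\mathcal M$. So it induces an isogeny $x^*G\to x_H^*G$ with kernel $H$.
Conditions (a) and (c) of Definition~\ref{def:isog} are clear.

For (b), let $H\subseteq H'$ have index $p^s$. Then $p^sH'\subseteq H$, so $p^sK_{H'}\subseteq K_H$. Hence
$K_{H'}/K_H$ is contained in $K_{H'/H}$, and the two have the same order. Condition (b) follows from the
uniqueness of $x_{H'}$. Now apply Theorem~B.
\end{proof}

For $\mathcal M=0$ this is the affine case of Lurie's theorem. For an example with $\mathcal M\neq0$, take a
unitary Shimura variety of signature $(a,b)$ with good reduction at a split prime. It carries a versal
$p$-divisible group of dimension $a$ and height $a+b$. Complete along the locus where the multiplicative part
has height $a-1$. There $G$ has height at most $b+1$, so Theorem~\ref{thm:pdiv} applies to small affine opens
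when $b\leq2p-3$, whatever the value of $a$.

\section{Failure at height $2p$}\label{sec:failure}

In this section $E$ is a Lubin--Tate spectrum of height $n=2p$ over $\overline{\F}_p$, and $T$ is the torus of
dimension $n$. We use three known facts.
\begin{itemize}
\item
For $1\leq d\leq n$, the ring $E^{K(\Z/p^r,d)}$ is even, and $\Spec E^0K(\Z/p^r,d)$ is the $p^r$-torsion of the
$d$-th exterior power of the $p$-divisible group of $E$~\cite[\S3]{HL}. In particular it is finite and flat over
$E_0$, and the inclusion $\Z/p\subseteq\Z/p^2$ induces a closed immersion.
\item
The geometric points of its generic fibre form the set $H^d(T;\Z/p^r)$, naturally in maps of
Eilenberg--Mac\,Lane spaces~\cite[\S4]{Lurie:III}.
\item
The evaluation map from $K(\Z/p,n)$ to the space of $E_\infty$ $E$-algebra maps $E^{K(\Z/p,n)}\to E$ is an
equivalence. This combines the equivalence $E^{K(\Z/p,n)}\simeq E[\Z/p]$ of~\cite[\S5.3]{HL} with the computation
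of the strict roots of unity of $E$ in~\cite[\S8]{BSY}.
\end{itemize}

\begin{proof}[Proof of Theorem~C]
Put $R_d=E^{K(\Z/p,d)}$. Finite flat group schemes are local complete intersections, so $\pi_0R_d$ is admissible.
The Adams action on $E$ induces multiplication by $\lambda^{\pm d}$ on the group scheme $\Spec\pi_0R_d$. Combining
it with the inverse scalar action on $K(\Z/p,d)$ gives an Adams action on $R_d$. We take $R=R_{2p}$ and $R'=R_2$.

The Pontryagin power~\cite{Thomas} is a map $K(\Z/p,2)\to K(\Z/p^2,2p)$ which sends the reduction of an integral
class $y$ to the reduction of $y^p$. Every $y\in H^2(T;\Z)$ is a sum of classes of square zero, so $y^p$ is
divisible by $p!$. Hence the induced map
\[
\Spec\pi_0R_2\lra\Spec E^0K(\Z/p^2,2p)
\]
sends the generic fibre into the closed subscheme $\Spec\pi_0R_{2p}$. By flatness it factors through that
subscheme. We obtain an $E_0$-algebra map
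\[
\gamma\colon\pi_0R_{2p}\lra\pi_0R_2.
\]
It is a morphism, because its composite with the surjective morphism $E^0K(\Z/p^2,2p)\to\pi_0R_{2p}$ is induced by
a map of spaces. On generic points it is $y\mapsto y^p/p$. If $e_1,\dots,e_{2p}$ is a basis of $H^1(T;\Z)$, it sends
$e_1e_2+\dots+e_{2p-1}e_{2p}$ to $(p-1)!\,e_1\cdots e_{2p}$, which is non-zero modulo $p$.

Suppose that an $E_\infty$ map $R_{2p}\to R_2$ induces $\gamma$. An $E_\infty$ map from $E$ to a $K(n)$-local
periodic ring is determined by the induced map of pairs~\cite[Theorem~5.0.2]{Lurie:II}, so we may take it to be a
map of $E$-algebras. By the third fact above, it comes from a map $K(\Z/p,2)\to K(\Z/p,2p)$. This is a mod $p$
cohomology operation, hence a polynomial in Steenrod operations on the fundamental class. Steenrod operations of
positive degree vanish on $T$, and so does $y\mapsto y^p$. The operation is therefore zero on $H^2(T;\Z/p)$, which
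is a contradiction.
\end{proof}

\begin{rem}
Theorem~B realizes all morphisms up to height $2p-3$, and Theorem~C shows that this fails at height $2p$. We leave
the two intervening heights open. The uniqueness in Theorem~B concerns rings with Adams actions. We make no claim
about $E_\infty$ structures which admit no such action, beyond the fact that each determines an isogeny structure,
and hence, in our range, an $E_\infty$ structure which does admit one.
\end{rem}

\begin{thebibliography}{99}\frenchspacing
\bibitem{Ando}
M.~Ando, Isogenies of formal group laws and power operations in the cohomology theories $E_n$,
Duke Math. J. {\bf79} (1995), 423--485.
\bibitem{AHS}
M.~Ando, M.~J.~Hopkins \& N.~P.~Strickland, The sigma orientation is an $H_\infty$ map,
Amer. J. Math. {\bf126} (2004), 247--334.
\bibitem{BR}
A.~Baker \& B.~Richter, $\Gamma$-cohomology of rings of numerical polynomials and $E_\infty$ structures on
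$K$-theory, Comment. Math. Helv. {\bf80} (2005), 691--723.
\bibitem{Bal:def}
W.~Balderrama, Deformations of homotopy theories via algebraic theories, arXiv:2108.06801.
\bibitem{Bal:power}
W.~Balderrama, Algebraic theories of power operations, J. Topol. {\bf16} (2023); arXiv:2108.06802.
\bibitem{Behrens}
M.~Behrens, The construction of $tmf$, in `Topological Modular Forms',
Math. Surveys Monogr. {\bf201} (2014), 131--188.
\bibitem{BL}
M.~Behrens \& T.~Lawson, Topological automorphic forms, Mem. Amer. Math. Soc. {\bf204} no.~958 (2010).
\bibitem{Bousfield}
A.~K.~Bousfield, On the homotopy theory of $K$-local spectra at an odd prime,
Amer. J. Math. {\bf107} (1985), 895--932.
\bibitem{BSY}
R.~Burklund, T.~M.~Schlank \& A.~Yuan, The chromatic Nullstellensatz, arXiv:2207.09929.
\bibitem{Goerss}
P.~G.~Goerss, Realizing families of Landweber exact homology theories,
Geom. Topol. Monogr. {\bf16} (2009), 49--78.
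\bibitem{GH}
P.~G.~Goerss \& M.~J.~Hopkins, Moduli spaces of commutative ring spectra, in `Structured Ring Spectra',
London Math. Soc. Lecture Note Ser. {\bf315} (2004), 151--200.
\bibitem{HL}
M.~J.~Hopkins \& J.~Lurie, Ambidexterity in $K(n)$-local stable homotopy theory, preprint (2013).
\bibitem{HS}
M.~Hovey \& N.~P.~Strickland, Morava $K$-theories and localisation,
Mem. Amer. Math. Soc. {\bf139} no.~666 (1999).
\bibitem{LN}
T.~Lawson \& N.~Naumann, Commutativity conditions for truncated Brown--Peterson spectra of height~$2$,
J. Topol. {\bf5} (2012), 137--168.
\bibitem{Lurie:II}
J.~Lurie, Elliptic cohomology II: Orientations, preprint (2018).
\bibitem{Lurie:III}
J.~Lurie, Elliptic cohomology III: Tempered cohomology, preprint (2019).
\bibitem{Lurie:SAG}
J.~Lurie, Spectral Algebraic Geometry, preprint (2018).
\bibitem{Noel}
J.~Noel, $H_\infty\neq E_\infty$, Contemp. Math. {\bf617} (2014), 237--240.
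\bibitem{Pstragowski}
P.~Pstr\k{a}gowski, Chromatic homotopy theory is algebraic when $p>n^2+n+1$,
Adv. Math. {\bf391} (2021), 107958.
\bibitem{Rezk:cong}
C.~Rezk, The congruence criterion for power operations in Morava $E$-theory,
Homology Homotopy Appl. {\bf11} (2009), 327--379.
\bibitem{Rezk:Koszul}
C.~Rezk, Rings of power operations for Morava $E$-theories are Koszul, arXiv:1204.4831.
\bibitem{Robinson}
A.~Robinson, Gamma homology, Lie representations and $E_\infty$ multiplications,
Invent. Math. {\bf152} (2003), 331--348.
\bibitem{Str:sub}
N.~P.~Strickland, Finite subgroups of formal groups, J. Pure Appl. Algebra {\bf121} (1997), 161--208.
\bibitem{Str:sym}
N.~P.~Strickland, Morava $E$-theory of symmetric groups, Topology {\bf37} (1998), 757--779.
\bibitem{Thomas}
E.~Thomas, The generalized Pontrjagin cohomology operations and rings with divided powers,
Mem. Amer. Math. Soc. {\bf27} (1957).
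\bibitem{Toda}
H.~Toda, On spectra realizing exterior parts of the Steenrod algebra, Topology {\bf10} (1971), 53--65.
\bibitem{Wall}
C.~T.~C.~Wall, Finiteness conditions for CW-complexes, Ann. of Math. {\bf81} (1965), 56--69.
\end{thebibliography}
\end{document}
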